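\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Wu}{\mathcal W^{\mathrm u}}
\newcommand{\Ecs}{E^{\mathrm{cs}}}
\newcommand{\Eu}{E^{\mathrm u}}
\newcommand{\mt}{\widetilde M}
\newcommand{\ft}{\widetilde f}
\newcommand{\fn}{\widetilde{\mathcal F}}

\title[Weak partial hyperbolicity in $3$-manifolds]{Weak partial hyperbolicity and the normally hyperbolic foliations of hyperbolic $3$-manifolds}
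\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study diffeomorphisms of closed $3$-manifolds that preserve a two-dimensional foliation and expand it normally. These are the dynamically coherent weakly partially hyperbolic diffeomorphisms; no contraction and no invariant line field is assumed inside the leaves. We show that on a hyperbolic $3$-manifold such a foliation is always the weak stable foliation of a topological Anosov flow. This completes the classification of normally hyperbolic foliations of hyperbolic $3$-manifolds. It also shows that an orientable hyperbolic $3$-manifold carries a dynamically coherent robustly transitive diffeomorphism exactly when it carries an Anosov flow.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed $3$-manifold $M$ is \emph{weakly partially hyperbolic} if its derivative preserves a splitting
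\[ TM=\Ecs\oplus \Eu \]
into a plane field and a line field, where vectors in $\Eu$ are uniformly expanded, and are expanded more than vectors in $\Ecs$. Nothing else is asked of $\Ecs$. When it splits further into a contracted line field and an intermediate one, we call $f$ \emph{strongly} partially hyperbolic.

For dynamics, the weak notion is the one that arises naturally. D\'iaz, Pujals and Ures proved that if $f$ is $C^1$-robustly transitive in dimension $3$, then $f$ or $f^{-1}$ is weakly partially hyperbolic \cite{DPU,BDP}. In general it need not be strongly partially hyperbolic.

For topology, the basic example is the time-one map of an Anosov flow, and one would like to know whether every example on a large manifold comes with such a flow (see \cite{Pot18} for this program). In the strong case this is now well understood. Barthelm\'e, Fenley, Frankel and Potrie treated dynamically coherent diffeomorphisms of hyperbolic manifolds \cite{BFFP}. Fenley and Potrie then removed the coherence assumption \cite{FP24}, and later treated transitive diffeomorphisms of all $3$-manifolds \cite{FP26}. In each of these works the orbits of the flow are found among the curves tangent to the intermediate line field. A weakly partially hyperbolic diffeomorphism has no such curves.

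In this article we produce the Anosov flow for dynamically coherent weakly partially hyperbolic diffeomorphisms of hyperbolic $3$-manifolds.

\subsection{Integrability and normal hyperbolicity}
A weakly partially hyperbolic diffeomorphism is \emph{dynamically coherent} if it preserves a foliation $\cF$ tangent to $\Ecs$, called the \emph{center-stable foliation}. Up to replacing $f$ by $f^{-1}$, such foliations are exactly the two-dimensional \emph{normally hyperbolic foliations} of Hirsch, Pugh and Shub \cite{HPS}.

A center-stable foliation has no Reeb components \cite{DPU,BBI}. As far as we know, this was the only known restriction on the hyperbolic manifolds that can carry one.

\subsection{Results}

\begin{thmintro}[Hyperbolic manifolds]\label{t.hyp}
Let $f$ be a dynamically coherent weakly partially hyperbolic diffeomorphism of a closed hyperbolic $3$-manifold. Then its center-stable foliation is the weak stable foliation of a transitive topological Anosov flow. Moreover, an iterate of $f$ has a lift to the universal cover that fixes every lifted leaf.
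\end{thmintro}

No recurrence is assumed. The one-dimensional normally hyperbolic foliations of hyperbolic manifolds were determined in \cite{FP24}, so we obtain the full list.

\begin{corollary}\label{c.nh}
Every normally hyperbolic foliation of positive codimension of a closed hyperbolic $3$-manifold is the orbit foliation or the weak stable foliation of a topological Anosov flow.
\end{corollary}

Call a robustly transitive diffeomorphism dynamically coherent if it or its inverse is so in the sense above.

\begin{corollary}\label{c.rt}
A closed orientable hyperbolic $3$-manifold carries a dynamically coherent robustly transitive diffeomorphism if and only if it carries an Anosov flow.
\end{corollary}

For instance, the non-integral surgeries on the figure-eight knot have taut foliations but no Anosov flow \cite{Yu}, so they carry no such diffeomorphism.

\begin{thmintro}[Seifert manifolds]\label{t.seif}
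Let $f$ be a transitive, dynamically coherent, weakly partially hyperbolic diffeomorphism of a closed Seifert manifold whose fundamental group is not virtually solvable. If $f$ is homotopic to the identity, then its center-stable foliation is the weak stable foliation of a transitive topological Anosov flow.
\end{thmintro}

Both theorems rest on a statement that holds in any manifold. We say that $\cF$ is \emph{$f$-minimal} if $M$ is the only non-empty closed $f$-invariant union of leaves. This holds when $f$ is transitive, because any other such set would be a repeller \cite{BW}.

\begin{thmintro}\label{t.gen}
Let $f$ be a dynamically coherent weakly partially hyperbolic diffeomorphism of a closed $3$-manifold whose fundamental group is not virtually solvable. Suppose that $\cF$ is $f$-minimal and that $f$ is homotopic to the identity, and let $\ft$ be the lift given by the homotopy. Then either
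\begin{enumerate}[label=\rm(\roman*)]
\item $\cF$ is the weak stable foliation of a transitive topological Anosov flow, and $\ft$ fixes every lifted leaf, or
\item $\cF$ is $\R$-covered and uniform, and $\ft$ translates its leaf space.
\end{enumerate}
\end{thmintro}

These results classify the foliation, not the dynamics of $f$ inside its leaves. They all use dynamical coherence, and we do not decide whether Corollary~\ref{c.rt} holds without it.

\subsection{Remarks and references}
The strategy comes from \cite{BFFP}. Its key idea is that a lift at bounded distance from the identity cannot displace a half-space bounded by a leaf, and so must either fix leaves or translate them. We use two results of that paper, which are proved there for arbitrary foliation-preserving homeomorphisms (Propositions~\ref{p.dich} and~\ref{p.core} below). Our proof of minimality in \S\ref{ss.min} follows the plan of \cite[Proposition 3.15]{BFFP}, with a fixed point index in place of the stable foliation. The analysis of fixed leaves in \cite[\S4, \S6]{BFFP} takes place in the stable and center foliations. Replacing it is the main new step, and is done in \S\ref{s.fixed} and \S\ref{s.flow}.

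Asaoka \cite{Asa} showed that a $C^2$ foliation of a $3$-manifold with a tangent, transversely contracting \emph{flow} is an Anosov foliation. Potrie \cite{Pot15} studied weakly partially hyperbolic diffeomorphisms of the $3$-torus. The markers that we use are due to Thurston and to Calegari and Dunfield \cite{CD}. The idea of obtaining an Anosov flow by flowing towards a distinguished ideal point of each leaf appears in work of Calegari \cite{Cal06} and of Barthelm\'e, Fenley and Potrie \cite{BFP}.

\section{Outline and discussion}

\begin{definition}
A $C^1$ diffeomorphism $f$ of a closed connected $3$-manifold $M$ is \emph{weakly partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=\Ecs\oplus\Eu$ with $\dim \Eu=1$, and $n>0$, such that
\[ \|Df^n|_{\Eu(x)}\|>\max\{1,\|Df^n|_{\Ecs(x)}\|\}\quad\text{for all }x\in M. \]
It is \emph{dynamically coherent} if it preserves a continuous foliation $\cF$ with $C^1$ leaves tangent to $\Ecs$.
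\end{definition}

\subsection{Setup}\label{ss.setup}
From now on $f$ and $\cF$ are as in this definition, and $\Gamma=\pi_1(M)$ is not virtually solvable. Background results are stated in the appendices.

The bundle $\Eu$ is tangent to an invariant foliation $\Wu$ without closed leaves \cite{HPS}. We choose a Riemannian metric, with distance $d$, for which $f$ multiplies the length of every unstable arc by at least some $\lambda>1$.

Let $\pi\colon\mt\to M$ be the universal cover, $\fn$ the lifted foliation, and $\cL$ its leaf space. We write $L_x$ for the leaf through $x$, and $D(x,r)$ for the closed disk of radius $r$ about $x$ in $L_x$. By Theorem~\ref{t.nov}, each leaf of $\fn$ is a properly embedded plane and meets each transversal at most once.

Cover $M$ by finitely many small charts $\mathbb D^2\times(0,1)$ whose horizontal disks lie in leaves of $\cF$ and whose vertical arcs are unstable arcs of length less than $1$. We call their lifts \emph{boxes}. A leaf of $\fn$ meets a box in at most one disk, and an unstable leaf meets it in at most one arc.

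For $x\in\mt$ and $L\in\cL$, let $u(x,L)$ be the length of the unstable arc from $x$ to $L$, or $\infty$ if there is no such arc. Compactness of $M$ and continuity of holonomy give two facts.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Two points of one leaf that are close in $\mt$ are close in that leaf, uniformly.
\item\label{P2} Given $r,\delta>0$ there is $\eps>0$ such that $d(x,L)\le\eps$ implies $u(y,L)<\delta$ for all $y\in D(x,r)$.
\end{enumerate}

\subsubsection{Good lifts}
Following \cite{BFFP}, a lift $\ft$ of $f$ is \emph{good} if it commutes with $\Gamma$. It then moves points a bounded distance. Lifting a homotopy from the identity to $f$ produces a good lift.

\subsection{Outline of the paper}

\subsubsection{The dichotomy}
In \S\ref{s.dich} we show that if $\cF$ is $f$-minimal, or if $M$ is hyperbolic, then:
\begin{itemize}
\item[$(\star)$] either $\cF$ is minimal and $\ft$ fixes every leaf, or $\cF$ is $\R$-covered and uniform and $\ft$ translates $\cL$.
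\end{itemize}

\subsubsection{Fixed leaves}
In the first case the leaves are hyperbolic planes. Since $\ft$ fixes every leaf and expands unstable arcs, a forward orbit must leave for good the region where its leaf is close to any other given leaf. A dense set of rays lie in such regions, and they act as barriers. This gives, in \S\ref{s.fixed}:
\begin{itemize}
\item[$(\star\star)$] all forward orbits in a leaf converge to one ideal point, which varies continuously with the leaf.
\end{itemize}
In \S\ref{s.flow} we show that the geodesics pointing to these ideal points are the orbits of a topological Anosov flow. This proves Theorem~\ref{t.gen}.

\subsubsection{Translations}
In a Seifert manifold a translation can be undone with the fiber (\S\ref{s.seif}). In a hyperbolic manifold it is excluded by the invariant cores of \cite{BFFP} (\S\ref{s.hyp}).

\section{Foliations and good lifts}\label{s.dich}

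\subsection{The dichotomy}
A \emph{translation} of an open interval is a homeomorphism of it without fixed points.

\begin{proposition}[{\cite[Corollary 3.4, Proposition 3.7, Corollary 3.8]{BFFP}}]\label{p.dich}
Let $\ft$ be a good lift of a homeomorphism of $M$ that is homotopic to the identity and preserves a taut foliation. The set $\Lambda$ of leaves fixed by $\ft$ is closed and $\Gamma$-invariant, and $\ft$ preserves each side of each leaf of $\Lambda$. Each component of the complement of $\Lambda$ in the leaf space is an open interval on which $\ft$ acts as a translation. If $\Lambda=\emptyset$, the foliation is $\R$-covered and uniform.
\end{proposition}

We will also need the following version of \cite[Lemma 3.11]{BFFP}.

\begin{lemma}\label{l.bdd}
Let $g$ be a homeomorphism of $\mt$ that fixes every leaf of $\fn$ and commutes with a finite index subgroup of $\Gamma$. Then the leafwise distance from $x$ to $g(x)$ is bounded.
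\end{lemma}

\begin{proof}
A leafwise path from $x$ to $g(x)$ lifts to a nearby path starting at any nearby point $y$. The lift ends close to $g(y)$ and in the same leaf. By \ref{P1}, the distance in question is therefore locally bounded. It is also invariant under a cocompact group.
\end{proof}

\subsection{Invariant measures}

\begin{lemma}\label{l.meas}
If $f$ has a good lift and $\cF$ is $f$-minimal, then $\cF$ has no invariant transverse measure. In particular it has no compact leaf, and is taut.
\end{lemma}

\begin{proof}
Otherwise the invariant transverse measures form a cone with compact convex base, on which $f$ acts projectively. By the Schauder--Tychonoff theorem some such measure $\mu$ is preserved up to scale. Its support is $M$, by $f$-minimality. By compactness, every unstable arc of length $1$ has mass at least some $a>0$.

Let $J\subset\mt$ be such an arc. The mass of $\ft^n(J)$ is at least $a(\lambda^n-1)$. On the other hand, $\ft$ moves points a bounded distance, so the endpoints of $\ft^n(J)$ are joined by a path covered by $O(n)$ boxes. Each leaf crossing the interior of $\ft^n(J)$ separates these endpoints, and so meets one of those boxes. Hence the mass of $\ft^n(J)$ is $O(n)$, a contradiction.
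\end{proof}

\subsection{Minimality in hyperbolic manifolds}\label{ss.min}

\begin{proposition}\label{p.min}
Suppose that $M$ is hyperbolic, that $f$ is homotopic to the identity, and that the resulting good lift $\ft$ fixes a leaf. Then $\cF$ is minimal and $\ft$ fixes every leaf.
\end{proposition}

The map $\ft$ descends to every finite cover of $M$, so in the proof we may assume that $M$ and $\cF$ are oriented. Since $\Gamma$ contains no $\ZZ^2$, Theorem~\ref{t.nov} shows that compact leaves have negative Euler characteristic and that $\cF$ is taut. Thus Proposition~\ref{p.dich} applies.

Call a leaf $L\in\Lambda$ \emph{repelling} if it contains a point $x$ fixed by some $\ft^n$ with $n>0$. The unstable leaf of $x$ parametrizes a neighborhood of $L$ in $\cL$, and $\ft^n$ expands it. So a repelling leaf is isolated in $\Lambda$, and $\ft^n$ moves the nearby leaves away from it.

Let $X\subset\pi(\Lambda)$ be a minimal set of $\cF$ with $X\ne M$, and let $V$ be a component of $\mt\smallsetminus\pi^{-1}(X)$. Its closure $\overline V$ is a simply connected manifold bounded by leaves of $\Lambda$, and is invariant under $\ft$. Let $G<\Gamma$ be its stabilizer and let $N=\overline V/G$. Then $\ft$ induces a homeomorphism $f_N$ of $N$ that preserves each boundary component.

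For $x\in\overline V$, let $r(x)\in(0,\infty]$ be the length of the largest unstable arc through $x$ contained in $\overline V$. This function descends to $N$, has a positive lower bound on each compact set, and satisfies $r\circ f_N\ge\lambda r$. By Theorem~\ref{t.dip}, there is a compact set $A\subset N$ outside of which $r<1$. Therefore
\begin{equation}\label{e.trap}
\text{for each compact } C\subset N,\quad f_N^n(C)\subset A\ \text{ for all large } n.
\end{equation}

\begin{lemma}\label{l.index}
Each component $\Sigma$ of $\partial N$ is a surface of finite type. If $\chi(\Sigma)\neq0$, then its lifts are repelling.
\end{lemma}

\begin{proof}
Let $L\subset\partial\overline V$ cover $\Sigma$. Since $\ft|_L$ commutes with $\pi_1(\Sigma)$, the map $f_N$ acts trivially on $H_1(\Sigma)$. By \eqref{e.trap}, all of $H_1(\Sigma)$ is carried by a compact subsurface containing $A\cap\Sigma$. So $\Sigma$ has finite type.

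Choose a compact core $S\subset\Sigma$ containing $A\cap\Sigma$, and $n>0$ with $f_N^n(S)\subset S$. The preimage $\widetilde S\subset L$ is the universal cover of $S$, and is contractible. The map $\ft^n\colon\widetilde S\to\widetilde S$ commutes with the deck group, so it is equivariantly homotopic to the identity. The index of a fixed point class is a homotopy invariant \cite[Chapter I]{Jia}, so the class determined by $\ft^n$ has index $\chi(S)=\chi(\Sigma)$. If this is not zero, then $\ft^n$ has a fixed point in $L$.
\end{proof}

\begin{lemma}\label{l.noexc}
The minimal set $X$ is a compact leaf, and its lifts are repelling.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.index}, it suffices to prove the first claim. Suppose it fails. Then the leaves of $X$ are non-compact, and none of their lifts is isolated in $\Lambda$. By Lemma~\ref{l.index}, every component of $\partial N$ is an open annulus.

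We can therefore enlarge the nucleus $N_0$ of Theorem~\ref{t.dip} so that the base of each arm is $S^1\times[0,\infty)$. Then $N$ deformation retracts to $N_0$, so $\pi_1(N_0)=G$. The boundary of $N_0$ is made of annuli, so it consists of tori, and these are compressible because $G$ contains no $\ZZ^2$. Moreover $N_0$ is irreducible: a sphere in $V$ bounds a ball in $\mt\cong\R^3$, and this ball contains no leaf, so it lies in $V$. Hence $N_0$ is a solid torus and $G\cong\ZZ$.

Now let $J\subset V$ be a compact unstable arc, and let $\widehat A\subset\overline V$ be a compact set that projects onto $A$. By \eqref{e.trap}, $\ft^n(J)\subset G\cdot\widehat A$ for large $n$. The arc $\ft^n(J)$ also lies in a ball of radius $O(n)$ about a fixed base point. Since $G$ is generated by a loxodromic element, only $O(n)$ translates of $\widehat A$ meet this ball. So $\ft^n(J)$ is covered by $O(n)$ boxes, and has length $O(n)$. This contradicts the expansion of unstable arcs.
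\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.min}]
The set $\pi(\Lambda)$ is non-empty, closed and saturated. If one of its minimal sets is $M$, we are done. Otherwise, by Lemma~\ref{l.noexc}, each of them is a compact leaf whose lifts are isolated in $\Lambda$. No other leaf of $\pi(\Lambda)$ can accumulate on such a leaf. So every leaf of $\pi(\Lambda)$ is compact, and every leaf of $\Lambda$ is repelling.

Lift a closed transversal through one of these leaves. We obtain a positive transversal from some $L\in\Lambda$ to another leaf of $\Lambda$. Let $L'$ be the first leaf of $\Lambda$ that it meets after $L$. The leaves in between lie in one component of $\cL\smallsetminus\Lambda$, on which $\ft$ is a translation. This translation is positive because $L$ is repelling, and negative because $L'$ is repelling. This is a contradiction.
\end{proof}

\section{Dynamics in fixed leaves}\label{s.fixed}

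In this section and the next, $\cF$ is minimal and $\ft$ is a good lift that fixes every leaf. By Lemma~\ref{l.meas} and Theorem~\ref{t.candel}, the leaves carry hyperbolic metrics that vary continuously. From now on leafwise distances, disks and angles refer to these metrics, for which \ref{P1} and \ref{P2} still hold. By Lemma~\ref{l.bdd}, there is $K\ge1$ with $\ft(x)\in D(x,K)$ for all $x$.

We will use minimality in the following form, which follows from compactness.
\begin{enumerate}[label=(P\arabic*),start=3]
\item\label{P3} For each non-empty open set $O\subset\mt$ there is $R>0$ such that every disk $D(x,R)$ meets $\Gamma\cdot O$.
\end{enumerate}

\begin{proposition}\label{p.funnel}
Each leaf $L$ has an ideal point $c(L)\in\partial_\infty L$ such that $\ft^n(x)\to c(L)$ as $n\to+\infty$, for all $x\in L$. The unit vector at $x$ pointing to $c(L_x)$ depends continuously and $\Gamma$-equivariantly on $x$.
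\end{proposition}

\subsection{Thin sets}
The \emph{thin set} of a leaf $L'$ is the open set
\[ \Omega(L')=\{x\in\mt \mid u(x,L')<1\}. \]

\begin{lemma}\label{l.escape}
If $B\subset\mt$ is compact and disjoint from $L'$, then $\ft^n(B)$ is disjoint from $\Omega(L')$ for all large $n$.
\end{lemma}

\begin{proof}
Since $\ft$ fixes $L'$, for $x\in B$ we have
\[ u(\ft^n(x),L')\ge\lambda^n u(x,L')\ge\lambda^n d(B,L'). \]
The distance $d(B,L')$ is positive because $L'$ is closed.
\end{proof}

\subsection{Markers}
Fix $\eps_0>0$ such that every subset of $\mt$ of diameter less than $\eps_0$ lies in a box. By a \emph{marker} we mean an $\eps_0$-marker (Definition~\ref{d.marker}). This is a thin band made of geodesic rays in leaves $L_\theta$, for $\theta\in[0,1]$. Each cross-section of a marker lies in a box, so
\begin{equation}\label{e.marker}
\text{a marker is contained in }\Omega(L_\theta)\text{ for each of its leaves }L_\theta.
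\end{equation}
We say that the marker \emph{crosses} the leaves $L_\theta$ with $0<\theta<1$.

\begin{lemma}\label{l.dense}
For every leaf $L$, the endpoints of the markers that cross $L$ are dense in $\partial_\infty L$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t.pocket}, there are a marker, a leaf that it crosses, and a second marker with a different endpoint in that leaf. So there is an open interval of leaves that are crossed by both markers, and in which the two endpoints are distinct. The geodesics joining these endpoints vary continuously with the leaf. Hence there is a non-empty open set $O$, each point of which is at leafwise distance at most $1$ from one of these geodesics.

By \ref{P3}, each point $x\in L$ is then within $R+1$ of a geodesic of $L$ whose two ideal points are endpoints of markers crossing $L$. If $x$ is close to $\xi\in\partial_\infty L$, then so is one of these two ideal points.
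\end{proof}

\subsection{Finding the ideal point}

\begin{lemma}\label{l.cone}
For each $\eta\in(0,1)$ there is $n_0$ such that, for all $y\in\mt$, the set
\[ C_y=\bigcup_{n\ge n_0}\ft^n\bigl(D(y,K)\bigr)\subset L_y \]
is disjoint from $D(y,1/\eta)$ and has visual diameter less than $\eta$ as seen from $y$.
\end{lemma}

\begin{proof}
Since $\ft$ commutes with $\Gamma$ and $M$ is compact, it is enough to find $n_0$ for all $y$ near a given point $x$.

By Lemma~\ref{l.dense}, there are finitely many markers crossing $L_x$ whose endpoints cut the circle of directions at $x$ into arcs shorter than $\eta/2$. Choose $r_0>0$ and a compact neighborhood $U$ of $x$ such that, for $y\in U$, these markers cross $L_y$, their rays in $L_y$ start in $D(y,r_0)$, and their endpoints still cut the directions at $y$ into arcs shorter than $\eta/2$.

Choose $r>\max\{r_0,1/\eta\}$ so large that, for any geodesic ray starting in $D(y,r_0)$, the part outside $D(y,r)$ is seen from $y$ within angle $\eta/8$ of the endpoint. Let $Q_y\subset L_y$ be the union of $D(y,r)$ and the rays of our markers. A path outside $D(y,r)$ that crosses the sector of half-width $\eta/8$ about one of the endpoints must meet the corresponding ray. So each component of $L_y\smallsetminus Q_y$ has visual diameter at most $3\eta/4$.

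Now choose a leaf $L'\ne L_x$ so close to $L_x$ that it is a leaf of each of our markers and that $D(x,r)\subset\Omega(L')$. Shrink $U$ so that it misses $L'$ and so that $D(y,r)\subset\Omega(L')$ for all $y\in U$. Together with \eqref{e.marker}, this gives $Q_y\subset\Omega(L')$.

The set $B=\bigcup_{y\in U}D(y,K)$ is compact and disjoint from $L'$. By Lemma~\ref{l.escape}, there is $n_0$ such that $C_y$ misses $\Omega(L')$, and hence $Q_y$, for all $y\in U$. Finally, $C_y$ is connected, since $\ft^{n+1}(y)$ lies in both $\ft^n(D(y,K))$ and $\ft^{n+1}(D(y,K))$. So $C_y$ lies in one component of $L_y\smallsetminus Q_y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.funnel}]
By Lemma~\ref{l.cone}, the forward orbits of all points of $D(y,K)$ converge to one ideal point of $L_y$. This point is locally constant along the leaf, so it depends only on the leaf. The same lemma shows that the unit vectors pointing from $y$ to $\ft^n(y)$ converge uniformly in $y$. They are continuous and equivariant for each large $n$, and so is their limit.
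\end{proof}

\section{The Anosov flow}\label{s.flow}

Let $\psi_t$ move each point $x$ at unit speed along the geodesic of $L_x$ that points to $c(L_x)$. By Proposition~\ref{p.funnel}, this defines a continuous flow without fixed points, on $\mt$ and on $M$.

\begin{theorem}\label{t.fixed}
Suppose that $\cF$ is minimal and that a good lift of $f$ fixes every leaf. Then $\psi$ is a transitive topological Anosov flow with weak stable foliation $\cF$.
\end{theorem}

Identify a leaf $L$ with the upper half-plane so that $c(L)=\infty$. Then $\psi_t(a,b)=(a,e^tb)$. So $\psi_t$ does not increase leafwise distances for $t\ge0$, and all orbits in $L$ are forward asymptotic. It remains to show that distinct leaves separate along forward orbits. This needs an argument, because we have not shown that the orbits of $\ft$ stay close to those of $\psi$.

\subsection{Orbits in nearby leaves}

\begin{lemma}\label{l.follow}
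There are $\eps_1,R_1>0$ with the following property. Let $x\in\mt$, and let $(y_n)_{n\ge0}$ be points of one leaf $L'$ with $d(y_n,\psi_n(x))\le\eps_1$. Then $y_{n+1}\in D(y_n,3/2)$, and the sequence $(y_n)$ is at Hausdorff distance at most $R_1$ in $L'$ from the forward $\psi$-orbit of $y_0$.
\end{lemma}

\begin{proof}
Both $\psi_1(y_n)$ and $y_{n+1}$ lie in $L'$ and are close to $\psi_{n+1}(x)$. By \ref{P1}, they are at leafwise distance at most $1/2$ if $\eps_1$ is small. So each step of the sequence has length at most $3/2$ and increases $\log b$ by at least $1/2$. The sequence is therefore a quasigeodesic with universal constants that converges to $c(L')$, and the Morse lemma applies.
\end{proof}

\subsection{A closed orbit with expanding holonomy}

\begin{lemma}\label{l.closed}
There are a leaf $L_0$, points $p_k\to c(L_0)$ on one $\psi$-orbit in $L_0$, and $\delta_0>0$, with the following property. Arbitrarily close to $L_0$ there are leaves $L''$ such that $d(p_k,L'')\ge\delta_0$ for all large $k$.
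\end{lemma}

\begin{proof}
Let $x\in\mt$ project to a point that is recurrent for $f^{-1}$. Let $J$ be a compact unstable arc with $x$ in its interior, and let $I\subset\cL$ be the interval of leaves meeting $J$. There are $n>0$ and $\gamma\in\Gamma$ such that the arc $\gamma\ft^{-n}(J)$ lies in as small a neighborhood of $x$ as we like. Since $\ft$ fixes every leaf, the leaves meeting this arc are those of $\gamma I$. So we can arrange that $\gamma I\subset\operatorname{int}I$. Replacing $\gamma$ by $\gamma^2$, we may assume that it preserves all orientations.

Let $I_0=\bigcap_{k\ge0}\gamma^kI$, which is a point or a closed interval. Let $L_0$ and $L^+$ be the upper endpoints of $I_0$ and $I$. Then $\gamma$ fixes $L_0$, and $\gamma^kL'$ decreases to $L_0$ for every $L'\in(L_0,L^+]$.

Since $M$ is compact, the displacement of $\gamma$ on $L_0$ is bounded below, so $\gamma$ acts on $L_0$ as a hyperbolic isometry. It fixes $c(L_0)$ by equivariance. Its axis is therefore an orbit of $\psi$, which projects to a closed orbit $o$ in $M$. Fix a point $p$ on the axis and set $p_k=\gamma^kp$.

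Choose $\delta_0$ so that every leaf at distance less than $\delta_0$ from $p$ belongs to $I$. If $L''\in(L_0,L^+]$, then $\gamma^{-k}L''\notin I$ for all large $k$, and so
\[ d(p_k,L'')=d(p,\gamma^{-k}L'')\ge\delta_0 . \]
It remains to show that $c(L_0)$ is the attracting fixed point of $\gamma$.

Suppose instead that it is the repelling one. Then $\psi_n(p)=\gamma^{-k_n}q_n$, where $k_n\ge0$ tends to infinity and the $q_n$ lie in a compact segment of the axis. Thus $d(\psi_n(p),L')=d(q_n,\gamma^{k_n}L')$. So if $L_1>L_0$ is close enough to $L_0$, there are numbers $e_n\to0$ such that
\[ d(\psi_n(p),L')<e_n\le\eps_1\quad\text{for all }n\ge0\text{ and }L'\in[L_0,L_1]. \]
Let $O$ be the open set of points that lie on leaves of $(L_0,L_1)$ at distance less than $e_0$ from $p$. Given $y\in O$, set $y_0=y$ and choose $y_n\in L_y$ within $e_n$ of $\psi_n(p)$. By Lemma~\ref{l.follow}, for each $t\ge0$ the point $\psi_t(y)$ lies in some $D(y_n,R_1)$, and necessarily $n\ge\frac23(t-R_1)$.

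Let $R$ be given by \ref{P3} for $O$. Since $\psi_t$ does not increase leafwise distances, every point of $\psi_t(M)$ is at leafwise distance at most $R+R_1$ from a point within $e_n$ of $o$, for some $n\ge\frac23(t-R_1)$. So, for large $t$, the set $\psi_t(M)$ lies in any given neighborhood of the closed leafwise $(R+R_1)$-neighborhood of $o$. The latter is a compact subset of a single leaf, so it is not all of $M$. This contradicts $\psi_t(M)=M$.
\end{proof}

\subsection{Showing that the flow is Anosov}

\begin{lemma}\label{l.sep}
There is $\eps_2>0$ such that, if $d(\psi_t(x),L')\le\eps_2$ for all $t\ge0$, then $x\in L'$.
\end{lemma}

\begin{proof}
By \ref{P2}, there is $\eps'\le\eps_1$ such that a leaf within $\eps'$ of a point $y$ is at distance less than $\delta_0$ from every point of $D(y,R_1+1)$. Choose $\eps_2$ so that $d(z,L')\le\eps_2$ implies $u(z,L')<\eps'$.

Suppose that $L'\ne L_x$, and let $J_n$ be the unstable arc from $\psi_n(x)$ to $L'$. These arcs have length less than $\eps'$. Their interiors all meet the same leaves, namely those that separate $L_x$ from $L'$. Since $\cF$ is minimal, after applying a deck transformation we may assume that the leaf $L_0$ of Lemma~\ref{l.closed} is among them. Then so is one of the leaves $L''$ of that lemma.

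Let $y_n$ be the point where $J_n$ meets $L_0$. It is within $\eps'$ of both $\psi_n(x)$ and $L''$. By Lemma~\ref{l.follow}, the forward orbit of $y_0$ stays within $R_1$ of the sequence $(y_n)$. This orbit is asymptotic to the one containing the points $p_k$. So for each large $k$ there is $n$ with $p_k\in D(y_n,R_1+1)$, and hence $d(p_k,L'')<\delta_0$. This contradicts Lemma~\ref{l.closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fixed}]
Suppose that two forward orbits in $M$ stay $\eps$-close after reparametrization, where $\eps\le\eps_2$ is small. They lift to $\eps$-close orbits in $\mt$. By Lemma~\ref{l.sep} these lie in one leaf, and by \ref{P1} they are close in that leaf. Conversely, points that are close in a leaf have forward orbits that stay close. So the local weak stable set of a point is a neighborhood of that point in its plaque of $\cF$.

If two full orbits stay $\eps$-close, then their lifts are geodesics of one hyperbolic plane at bounded distance from each other. They therefore coincide, and corresponding points differ by a small time. So $\psi$ is expansive. Its local weak stable sets are disks, so Theorem~\ref{t.exp} shows that it is a topological Anosov flow with weak stable foliation $\cF$. It is transitive because $\cF$ is minimal (Appendix~\ref{a.flow}).
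\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.gen}]
By Lemma~\ref{l.meas}, $\cF$ is taut, so Proposition~\ref{p.dich} applies. The set $\pi(\Lambda)$ is closed, saturated and $f$-invariant, so it is empty or all of $M$. If it is empty, we are in case (ii). Otherwise $f$ fixes every leaf of $\cF$, so $f$-minimality is the same as minimality, and Theorem~\ref{t.fixed} gives case (i).
\end{proof}

\section{Proof of Theorem~\ref{t.seif}}\label{s.seif}

Since $f$ is transitive, $\cF$ is $f$-minimal. By Theorem~\ref{t.gen}, we may assume that $\cL\cong\R$ and that $\ft$ is a translation. As $\Gamma$ commutes with $\ft$, it preserves the orientation of $\cL$.

By Lemma~\ref{l.meas}, $\cF$ has no invariant transverse measure. So its leaves are hyperbolic, and $\Gamma$ preserves no Radon measure on $\cL$. In particular $\Gamma$ has no closed discrete orbit, and therefore has a unique minimal set in $\cL$ \cite[\S2.1]{Nav}. This set is invariant under $\ft$, so it is all of $\cL$. Thus $\cF$ is minimal.

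Let $z\in\Gamma$ be the class of a regular fiber. It generates an infinite cyclic normal subgroup, so its fixed set in $\cL$ is closed and $\Gamma$-invariant. If $z$ fixed every leaf, then by Lemma~\ref{l.bdd} it would be a non-trivial isometry of a hyperbolic plane with bounded displacement, which is impossible. So $z$ is a translation of $\cL$. An increasing homeomorphism cannot conjugate a translation to its inverse, so $z$ is central.

By minimality, each $z^m\ft^k$ acts on $\cL$ either freely or trivially. Suppose that this action of $\ZZ^2$ is free. By H\"older's theorem \cite[\S2.2]{Nav}, it is semiconjugate to a dense group of translations. So it preserves a unique Radon measure that gives mass $1$ to the fundamental domains of $z$. Since $\Gamma$ commutes with $z$ and $\ft$, it preserves this measure too, a contradiction.

Hence $z^m\ft^k$ fixes every leaf for some $k>0$ and $m\in\ZZ$. It is a good lift of $f^k$, and Theorem~\ref{t.fixed} applied to $f^k$ completes the proof. \qed

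\section{Translations in hyperbolic manifolds}\label{s.hyp}

The following is the part of \cite[Proposition 8.1]{BFFP} that we need, stated in the universal cover. There $\gamma$ is the class of a closed orbit of a regulating pseudo-Anosov flow.

\begin{proposition}[\cite{BFFP}]\label{p.core}
Let $\ft$ be a good lift of a homeomorphism of a closed hyperbolic $3$-manifold that is homotopic to the identity and preserves an $\R$-covered uniform foliation. Suppose that $\ft$ translates the leaf space. Then there are $\gamma\in\Gamma$ that translates the leaf space, and a set $T\subset\mt$ invariant under $\ft$ and $\gamma$, such that $T/\langle\gamma\rangle$ is compact and $T$ meets every leaf.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.hyp}]
By Mostow rigidity, we may replace $f$ by an iterate that is homotopic to the identity. Let $\ft$ be the resulting good lift. By Proposition~\ref{p.min} and Theorem~\ref{t.fixed}, it suffices to show that $\ft$ fixes some leaf.

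Suppose that it fixes none. Pass to a finite cover in which $M$ and $\cF$ are oriented, so that $\cF$ is taut. By Proposition~\ref{p.dich}, $\cF$ is $\R$-covered and uniform and $\ft$ translates $\cL$. Take $\gamma$ and $T$ from Proposition~\ref{p.core}, and identify $\cL$ with $\R$ so that $\gamma(\theta)=\theta+1$. Since $T/\langle\gamma\rangle$ is compact, there is $a>0$ such that every positively directed unstable arc of length $1$ that starts on $T$ covers an interval of $\cL$ of length at least $a$.

Let $\theta<\theta'$. Choose a point of $T$ on the leaf $\theta$, and a short positively directed unstable arc $J$ starting there that meets only leaves of $[\theta,\theta']$. For all large $n$, the arc $\ft^n(J)$ starts on $T$ and has length at least $1$. So $\ft^n([\theta,\theta'])$ has length at least $a$ for all large $n$.

Cutting $[0,1]$ into more than $1/a$ intervals, we find that $\ft^n([0,1])$ has length greater than $1$ for large $n$. But $\ft$ commutes with $\gamma$, so this length is exactly $1$, a contradiction.
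\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.nh}]
If the foliation has dimension $2$, apply Theorem~\ref{t.hyp} to $f$ or $f^{-1}$. In lower dimensions, neither the stable nor the unstable bundle can have dimension $2$. Indeed, it would be tangent to a foliation by planes, which is excluded by Theorem~\ref{t.ros}. Neither can have dimension $3$, since $M$ is compact. So the foliation and both bundles have dimension $1$. By \cite[Corollary 11.10 and its proof]{FP24}, the foliation is then the center foliation of a discretized Anosov flow, that is, the orbit foliation of a topological Anosov flow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.rt}]
Given the diffeomorphism, Theorems~\ref{t.hyp} and~\ref{t.sha} give an Anosov flow. Conversely, an Anosov flow on a hyperbolic $3$-manifold is transitive \cite{Bru}. By \cite{BD}, one of its time-$t$ maps is a $C^1$ limit of robustly transitive diffeomorphisms. Those close enough to it are dynamically coherent \cite{HPS}.
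\end{proof}

\appendix

\section{Foliations of $3$-manifolds}

A foliation is \emph{taut} if some closed transversal meets all of its leaves. It is \emph{$\R$-covered} if the leaf space of its lift to $\mt$ is a line, and \emph{uniform} if any two lifted leaves are at finite Hausdorff distance. The next statement collects theorems of Novikov, Palmeira and Goodman. See \cite{CC,Cal07}, and \cite{BBI} for the first assertion.

\begin{theorem}\label{t.nov}
Let $\cF$ be a two-dimensional foliation of a closed $3$-manifold $M$ that is transverse to a one-dimensional foliation without closed leaves. Assume that $\pi_1(M)$ is not virtually solvable. Then $\cF$ has no Reeb components. Moreover $\mt\cong\R^3$, each lifted leaf is a properly embedded plane that meets each transversal at most once, and the leaf space is a simply connected, possibly non-Hausdorff, $1$-manifold.

If $\cF$ has no compact leaves, or if $M$ and $\cF$ are oriented and $\cF$ has no torus leaves, then $\cF$ is taut.
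\end{theorem}

\begin{theorem}[Dippolito, see {\cite[Vol.~I, \S5.2]{CC}}]\label{t.dip}
Let $\cF$ be a cooriented foliation of codimension one of a closed manifold, with a transverse one-dimensional foliation. Let $N$ be the metric completion of a connected open saturated set. Then $N$ is the union of a compact connected \emph{nucleus} $N_0$ and finitely many \emph{arms} $B_i\times[0,1]$, attached along $\partial B_i\times[0,1]$. Each base $B_i\subset\partial N$ is non-compact with compact boundary. The arcs $\{b\}\times[0,1]$ lie in the transverse foliation, and $N_0$ can be chosen so that they are as short as desired.
\end{theorem}

\begin{theorem}[Rosenberg, see {\cite[Appendix B]{BFFP}}]\label{t.ros}
The only closed $3$-manifold with a foliation by planes is the $3$-torus.
\end{theorem}

\section{Uniformization and markers}

By \cite{Cal01}, a two-dimensional foliation of a $3$-manifold is isotopic to one with smooth leaves that vary continuously in the smooth topology. Leafwise metrics are understood in this smooth structure.

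\begin{theorem}[Candel \cite{Can}]\label{t.candel}
A two-dimensional foliation of a closed $3$-manifold with no invariant transverse measure has a leafwise metric of curvature $-1$ that varies continuously from leaf to leaf.
\end{theorem}

\begin{definition}\label{d.marker}
An \emph{$\eps$-marker} is a continuous map $m\colon[0,1]\times[0,\infty)\to\mt$ such that each $m(\theta,\cdot)$ is a geodesic ray in a leaf $L_\theta$, and each $m(\cdot,s)$ is a transversal of diameter less than $\eps$. Its \emph{endpoint} in $L_\theta$ is the ideal point of $m(\theta,\cdot)$.
\end{definition}

\begin{theorem}[Leaf pocket theorem, {\cite[\S5]{CD}}]\label{t.pocket}
Let $\cF$ be a taut foliation with hyperbolic leaves of a closed $3$-manifold. For each $\eps>0$ and each leaf $L$ of $\fn$, the endpoints of $\eps$-markers are dense in $\partial_\infty L$.
\end{theorem}

\section{Topological Anosov flows}\label{a.flow}

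A continuous flow $\psi$ without fixed points is \emph{expansive} if for each $\tau>0$ there is $\eps>0$ with the following property. If $d(\psi_t(x),\psi_{h(t)}(y))\le\eps$ for all $t\in\R$, where $h$ is continuous and $h(0)=0$, then $y=\psi_s(x)$ for some $|s|<\tau$. Asking for this inequality only for $t\ge0$, or only for $t\le0$, defines the local weak stable and weak unstable sets of $x$.

\begin{theorem}[Inaba--Matsumoto \cite{IM}, Paternain \cite{Pat}]\label{t.exp}
The local weak stable and weak unstable sets of an expansive flow on a closed $3$-manifold form two transverse foliations, except along finitely many closed orbits, where both have at least three prongs.
\end{theorem}

The flow is a \emph{topological Anosov flow} if there are no such exceptional orbits (see \cite[\S5]{BFP} for equivalent definitions). Its non-wandering set then has a spectral decomposition, and the repellers are unions of weak stable leaves. So the flow is transitive whenever its weak stable foliation is minimal.

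\begin{theorem}[Shannon \cite{Sha}]\label{t.sha}
A transitive topological Anosov flow on a closed orientable $3$-manifold is orbit equivalent to a smooth Anosov flow.
\end{theorem}

\end{document}
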